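# Exact noise thresholds for quantum communication and one-way key distribution via a χ² comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quantum capacity is positive exactly when the channel is not antidegradable for three families: all one-mode bosonic Gaussian channels, all generalized amplitude damping channels, and the qubit channels with independent bit and phase flips. We also determine the exact error tolerance of BB84 (14.64%) and of the six-state protocol (16.24%) under one-way classical post-processing. For the depolarizing channel we raise the lower bound on the threshold from 0.2029 to 0.2212. All these results follow from one principle: any advantage of the receiver in Bures χ²-divergence can be amplified to an advantage in mutual information.

## 1. Introduction

At what noise level does the quantum capacity $Q$ of a channel vanish? If the environment can simulate the receiver's output, the channel is called *antidegradable*, and $Q=0$ by no-cloning [2]. For most standard noise models, known codes fail well before this bound.

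### Best previous results

* **Gaussian channels.** The standard lower bound uses thermal inputs [3], and the antidegradable region is known [4]. For random displacements of variance $\sigma^2$ (with $[x,p]=i$), these give $Q>0$ for $\sigma<1/\sqrt e$ and $Q=0$ for $\sigma\ge1/\sqrt2$. Mele et al. [5] and Lin [6] recently improved the bounds for thermal loss and for random displacements, without closing the gap.
* **Generalized amplitude damping.** The channel is antidegradable exactly for damping $\gamma\ge1/2$ [7]. At positive temperature, numerical codes [8] leave a gap.
* **Independent bit and phase flips.** For equal flip probabilities, hashing tolerates 11.0%, with numerical improvements in [9, 10]. The no-cloning bound is 14.64%.
* **One-way key distribution.** For BB84, the tolerated error rate rose from 11.0% [11] to 12.4% [12] and then to about 12.9% [13, 14]. The upper bound is 14.64% [15, 12]. For the six-state protocol, about 14.6% is achievable [14], and the numerical upper bound is about 16.2% [12]. The *two-way* thresholds, a different problem, were recently determined [16].
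* **Depolarizing channel.** In terms of the total error probability $p$, the threshold is at least $0.2029$ [17] and at most $1/4$ [18].
* **General criteria.** Zhu and Wang [19] found a variance comparison that forces zero capacity. Hirche [20] showed that χ²-dominance of the environment at every blocklength is sufficient for zero private capacity.

### New results

**Theorem 1 (exact quantum thresholds).**

(a) Let a one-mode Gaussian channel act on covariance matrices by $\Gamma\mapsto M\Gamma M^T+N$, where the vacuum has covariance $I$. Then $Q>0$ if and only if $\det M>\sqrt{\det N}$. This also holds under any positive bound on the mean photon number.

(b) At every temperature, generalized amplitude damping has $Q>0$ if and only if $\gamma<1/2$.

(c) Independent bit and phase flips with probabilities $\delta_1,\delta_2\le1/2$ give $Q>0$ if and only if $(1-2\delta_1)^2+(1-2\delta_2)^2>1$.

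In particular, random displacements have $Q>0$ exactly for $\sigma<1/\sqrt2$. A thermal attenuator with $\bar n$ bath photons has $Q>0$ exactly when its transmissivity exceeds $(2\bar n+1)/(2\bar n+2)$.

**Theorem 2 (exact one-way key thresholds).** In the standard asymptotic model, recalled in Section 5, a positive key rate is achievable at error rate $\delta\le1/2$ if and only if

* $\delta<\frac12-\frac1{2\sqrt2}=0.14644\ldots$, for BB84;
* $4\delta(1-\delta)(2-\delta)<1$, that is $\delta<0.16243\ldots$, for the six-state protocol.

**Theorem 3.** The qubit depolarizing channel has positive quantum capacity for $p\le0.2212$ and positive private capacity for $p\le0.2436$.

These theorems follow from two general criteria. For a state $\sigma$ with eigenvalues $p_j$ and a Hermitian $\Delta$ supported on $\operatorname{supp}\sigma$, the Bures χ² form is
$$\chi^2(\Delta|\sigma)=\max_{K=K^\dagger}\big(2\operatorname{Tr}K\Delta-\operatorname{Tr}\sigma K^2\big)=\sum_{p_j+p_k>0}\frac{2|\Delta_{jk}|^2}{p_j+p_k}.$$

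**Theorem 4 (zero-capacity criteria).** All systems here are finite-dimensional.

(a) $Q(\mathcal N)=0$ if and only if, for every $n$ and every output operator $K$, the adjoint $\Lambda$ of $\mathcal N^{\otimes n}$ satisfies
$$\Lambda(K^\dagger K+KK^\dagger)\ \ge\ 2\,\Lambda(K)^\dagger\Lambda(K).\tag{1}$$

(b) Consider a wiretap channel with marginals $\mathcal B$ to Bob and $\mathcal E$ to Eve. Its private capacity is zero if and only if
$$\chi^2(\mathcal B^{\otimes n}\Delta\,|\,\mathcal B^{\otimes n}\sigma)\le\chi^2(\mathcal E^{\otimes n}\Delta\,|\,\mathcal E^{\otimes n}\sigma)\tag{2}$$
for every $n$, every full-rank input $\sigma$, and every traceless Hermitian $\Delta$.

The main new content in each theorem is achievability.

### The idea

Roozbehani and Polyanskiy [1] analyse sparse-graph codes by comparing channels in the less-noisy order. Their key observation is that the quantity to match is χ²-information, rather than Shannon capacity (see also [21]). Zero private capacity says precisely that Eve is less noisy than Bob at every blocklength. We show that χ² governs this quantum order too. Their extremality lemma also supplies the converse in Theorem 2.

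As in [17], we pass to a Gaussian limit and use two codewords. The new ingredient is a codeword with a *growing* Gaussian wavefunction. Bob's measurement is precise enough to separate it from an ordinary wave packet. A version of Hardy's uncertainty principle [22] shows that Eve cannot do so.

Logarithms are natural, and inner products are antilinear in the first argument. We use two standard facts.

* **(F1)** A wiretap channel has positive private capacity if and only if some $n$-letter ensemble with classical label $U$ has $I(U;B^n)>I(U;E^n)$. If the inputs are pure and $E$ is the whole environment, this difference is a coherent information, so $Q>0$ [23].
* **(F2)** For classical $U$, $H(U|E)\ge-\ln P_{\rm guess}(U|E)\ge1-P_{\rm guess}(U|E)$ [24].

## 2. The amplification theorem

Bob holds $B$, Eve holds $E$, and $S$ is a possibly trivial third system. All three are finite-dimensional.

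**Theorem 5.** Let $\Omega,w\in B\otimes S\otimes E$ be orthonormal. Suppose that Hermitian operators $X$ on $B$ and $Y$ on $BS$ satisfy
$$\|X\Omega-w\|^2+\|Y\Omega-iw\|^2<1.\tag{3}$$
Then for all large $n$ there is an ensemble of two pure states in $\operatorname{span}(\Omega,w)^{\otimes n}$ with $I(U;B^n)>I(U;E^n)$.

### Step 1: normal form

Subtracting scalars from $X$ and $Y$, we may assume $X\Omega,Y\Omega\perp\Omega$. This preserves (3). Write
$$X\Omega=\alpha w+\xi,\qquad Y\Omega=i\beta w+\eta,\qquad \xi,\eta\perp\Omega,w.$$
We may assume $\xi\ne0$. Otherwise, give Bob an ancilla qubit in state $|0\rangle$ and add a small multiple of its Pauli $\sigma_x$ to $X$. The ancilla changes no mutual information.

Put $d=\operatorname{Re}(\bar\alpha\beta)$. By (3),
$$2\|\xi\|\|\eta\|\le\|\xi\|^2+\|\eta\|^2<1-|\alpha-1|^2-|\beta-1|^2=2d-|\alpha+\beta-1|^2\le2d.$$
In particular $d>0$ and $\alpha\neq0$. Replace $w,X,Y$ by $\alpha w/|\alpha|$, $X/|\alpha|$ and $|\alpha|Y/d$. Then subtract a real multiple of $X$ from $Y$ to make $\operatorname{Re}\langle\xi,\eta\rangle=0$. This last step does not increase $\|\eta\|$. We obtain
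$$X\Omega=w+\xi,\qquad Y\Omega=(c+i)w+\eta,\qquad\eta=\frac{i\kappa}s\,\xi+\zeta,\tag{4}$$
where $c,\kappa$ are real, $s=\|\xi\|^2>0$, and $\zeta\perp\Omega,w,\xi$.

Set $r=\|\zeta\|$ and $s'=\|\eta\|^2=\kappa^2/s+r^2$. Then $ss'<1$, so we can fix $a$ with
$$s'<a<1/s.\tag{5}$$

### Step 2: the Gaussian limit

Let $T=|w\rangle\langle\Omega|+|\Omega\rangle\langle w|$, so that $T\Omega=w$. For $G\in\{T,X,Y\}$, put $G_n=n^{-1/2}\sum_{j=1}^nG^{(j)}$, where $G^{(j)}$ acts on the $j$-th copy.

Let $g_s$ denote the centred normal density of variance $s$. On $L^2(\mathbb R^3,\,dq\,du\,g_1(z)dz)$ define
$$\hat T=q,\qquad\hat X=q+u,\qquad\hat Y=-2i\partial_q-2i\kappa\,\partial_u+rz,\qquad\hat\Omega=e^{icq^2/4}\sqrt{g_1(q)g_s(u)}.$$
Thus, for real $x$,
$$(e^{ix\hat Y/2}\Psi)(q,u,z)=e^{irxz/2}\,\Psi(q+x,u+\kappa x,z).\tag{6}$$

We have $\hat Y\hat\Omega=((c+i)q+i\kappa u/s+rz)\hat\Omega$. The vectors $q\hat\Omega,u\hat\Omega,z\hat\Omega$ are orthogonal, with squared norms $1,s,1$. By (4), the three vectors $\hat G\hat\Omega$ therefore have the same Gram matrix as the three vectors $G\Omega$.

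The next lemma is a form of the quantum central limit theorem [25].

**Lemma 6.** Let $G_1,\dots,G_l\in\{T,X,Y\}$. Let each $F_j$ be a function in $C_c^\infty(\mathbb R)$ or a function $y\mapsto e^{it_jy}$ with $t_j$ real. Then
$$\langle\Omega^{\otimes n},F_1(G_{1,n})\cdots F_l(G_{l,n})\Omega^{\otimes n}\rangle\ \longrightarrow\ \langle\hat\Omega,F_1(\hat G_1)\cdots F_l(\hat G_l)\hat\Omega\rangle.$$

*Proof.* For exponentials, the left side is $(1-J/n+O(n^{-3/2}))^n$, where
$$J=\tfrac12\sum_jt_j^2\|G_j\Omega\|^2+\sum_{j<k}t_jt_k\langle G_j\Omega,G_k\Omega\rangle.$$
The right side is $e^{-J}$, because $\hat\Omega$ is a centred Gaussian and the $\hat G_j$ are linear in positions and momenta. The general case follows by Fourier inversion and dominated convergence. ∎

For $f\in C_c^\infty(\mathbb R)$, let $\tilde f(q)=f(q)e^{-icq^2/4}g_1(q)^{-1/2}$, which is again in $C_c^\infty$. Set
$$\Psi_{f,n}=\tilde f(T_n)\Omega^{\otimes n}\in\operatorname{span}(\Omega,w)^{\otimes n},\qquad\Psi_f=\tilde f(\hat T)\hat\Omega=f(q)\sqrt{g_s(u)}.$$

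### Step 3: an uncertainty principle

Since $as<1$, the function
$$m(y)=\int e^{aq^2/2}g_s(y-q)\,dq=(1-as)^{-1/2}\exp\frac{ay^2}{2(1-as)}$$
is finite. Fix $h\in C_c^\infty(\mathbb R)$ with $0\le h\le1$ and $h(0)=1$. For $x\in\mathbb C$ define
$$v_x(q,u,z)=(2\pi s)^{-1/4}\,h(q+u)\exp\Big(\frac{a(q+x)^2}4-\frac{(u+\kappa x)^2}{4s}+\frac{irxz}2\Big).$$
For real $x$, this is formally $h(\hat X)e^{ix\hat Y/2}\Psi_f$ with $f(q)=e^{aq^2/4}$.

Integrating $|v_x|^2$ first over $z$, and then over $q$ at fixed $y=q+u$, gives
$$\|v_x\|^2=e^{-(a-s')(\operatorname{Im}x)^2/2}\int h(y)^2\,m\big(y+(1+\kappa)\operatorname{Re}x\big)\,dy.$$
Since $a>s'$, there are constants $C,C',b>0$ such that
$$\|v_x\|\le C\exp\big(C'(\operatorname{Re}x)^2-b(\operatorname{Im}x)^2\big).\tag{7}$$

**Lemma 7.** For every $\varepsilon>0$, the vector $v_0$ lies in the closure of the set of finite sums $\varepsilon\sum_kc_kv_{x_k}$ with $x_k\in\mathbb R$, $c_k\in\mathbb C$ and $\sum_k|c_k|\le1$.

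*Proof.* Suppose not. The closure is convex and balanced, so the Hahn–Banach theorem gives a vector $\phi$ such that $F(x)=\langle\phi,v_x\rangle$ is bounded on $\mathbb R$ and $F(0)\ne0$.

The function $v_x$ is pointwise entire in $x$ and locally bounded in norm. Hence $F$ is entire, by Cauchy's formula and Fubini's theorem. By (7), $F$ has order at most 2 and is bounded on the region $C'(\operatorname{Re}x)^2\le b(\operatorname{Im}x)^2$.

The real axis cuts the rest of the plane into four sectors, each of opening strictly less than $\pi/2$. The function $F$ is bounded on their boundaries. By the Phragmén–Lindelöf principle it is bounded inside them.

Thus $F$ is constant by Liouville's theorem. But (7) shows that $F\to0$ along the imaginary axis, which contradicts $F(0)\ne0$. ∎

### Step 4: the two codewords

Fix $f_0\in C_c^\infty$ with $f_0\ge0$, $f_0(0)>0$ and $\|f_0\|_2=1$. Both $\Psi_{f_0}$ and $v_0$ are nonnegative, and both are positive near $q=u=0$. Therefore
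$$\theta:=\frac{|\langle\Psi_{f_0},v_0\rangle|^2}{1+\|v_0\|^2}>0.$$

Put $p_0=f_0^2*g_s$ and $m_1(y)=(1+y^2)m(y)$. The density $p_0$ has a finite second moment, and $\ln(1+m_1(y))=O(1+y^2)$. By dominated convergence, we can fix $\varepsilon>0$ so small that
$$\int p_0\ln(1+\varepsilon m_1)\,dy+(\pi+1)\varepsilon<\theta/2.\tag{8}$$

Use Lemma 7 to choose a sum $\varepsilon\sum_kc_kv_{x_k}$ close to $v_0$. Define
$$\hat D=\sum_kc_k\,h(\hat X)e^{ix_k\hat Y/2},\qquad f_1(q)=\varepsilon\,e^{aq^2/4}\,h(q/L).$$
By (6) and dominated convergence, $\hat D\Psi_{f_1}\to\varepsilon\sum_kc_kv_{x_k}$ as $L\to\infty$. We can therefore fix first the sum and then $L$ so that
$$\frac{|\langle\Psi_{f_0},\hat D\Psi_{f_1}\rangle|^2}{1+\|\hat D\Psi_{f_1}\|^2}>\theta/2.\tag{9}$$

From now on only $n$ varies. Let $\psi_j=\Psi_{f_j,n}$ and $Z_n=\|\psi_0\|^2+\|\psi_1\|^2$. The ensemble sends $\psi_j/\|\psi_j\|$ with probability $\|\psi_j\|^2/Z_n$.

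### Step 5: Bob's uncertainty is small

Bob measures $X_n$. Let $\mu_{j,n}$ be the spectral measure of $X_n$ in the unnormalized vector $\psi_j$. By Lemma 6 and Lévy's continuity theorem, $\mu_{j,n}$ converges weakly to the finite measure with density $p_j=f_j^2*g_s$. Note that $p_1\le\varepsilon^2m$.

The function $R(y)=\min\{\varepsilon m_1(y),\,\|f_1\|_2^2/\varepsilon\}$ is continuous, bounded, and bounded away from zero. Conditional entropy is at most the cross-entropy of any trial posterior. Using the trial posterior $(1,R)/(1+R)$ gives
$$Z_nH(U|B^n)\le\int\ln(1+R)\,d\mu_{0,n}+\int\ln(1+1/R)\,d\mu_{1,n}.$$
The limit of the second integral is at most
$$\int\frac{p_1}R\,dy\le\int\frac{\varepsilon^2m}{\varepsilon m_1}\,dy+\varepsilon=(\pi+1)\varepsilon.$$
Since $R\le\varepsilon m_1$, inequality (8) yields
$$\limsup_nZ_nH(U|B^n)<\theta/2.\tag{10}$$

### Step 6: Eve's uncertainty is larger

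The operator $D_n=\sum_kc_kh(X_n)e^{ix_kY_n/2}$ is a contraction on $(BS)^n$. Put $\psi'=D_n\psi_1$.

Let $0\le\Pi\le I$ be Eve's effect for guessing $U=1$. Her error probability is $e/Z_n$, where
$$e=\|(I-\Pi)^{1/2}\psi_0\|^2+\|\Pi^{1/2}\psi_1\|^2.$$
Since $D_n$ commutes with $\Pi$, we have $\|\Pi^{1/2}\psi'\|\le\|\Pi^{1/2}\psi_1\|$. Splitting $I=(I-\Pi)+\Pi$ and applying Cauchy–Schwarz gives
$$|\langle\psi_0,\psi'\rangle|\le\|(I-\Pi)^{1/2}\psi_0\|\,\|\psi'\|+\|\psi_0\|\,\|\Pi^{1/2}\psi'\|\le\sqrt{e\,(\|\psi_0\|^2+\|\psi'\|^2)}.$$
This holds for every $\Pi$. By (F2), Lemma 6 and (9),
$$\liminf_nZ_nH(U|E^n)\ \ge\ \lim_n\frac{|\langle\psi_0,D_n\psi_1\rangle|^2}{\|\psi_0\|^2+\|D_n\psi_1\|^2}\ >\ \theta/2.$$
Together with (10), this gives $H(U|E^n)>H(U|B^n)$ for all large $n$. Theorem 5 follows. ∎

## 3. Proof of Theorem 4

### (a) Quantum capacity

Suppose that (1) fails in expectation on a unit vector $\varphi$. Let $V$ be a Stinespring isometry of $\mathcal N^{\otimes n}$.

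Adding a scalar to $K$ leaves the difference of the two sides of (1) unchanged. We may therefore assume $v:=\Lambda(K)\varphi\perp\varphi$. The violation forces $v\ne0$, so we can scale $K$ to make $\|v\|=1/2$.

Put $\Omega=V\varphi$ and $w=2Vv$. Then $\langle w,K\Omega\rangle=1/2$, and so
$$\|K\Omega-w\|^2+\|K^\dagger\Omega\|^2=\langle\varphi,\Lambda(K^\dagger K+KK^\dagger)\varphi\rangle<2\|v\|^2=\tfrac12.$$
By the parallelogram law, $X=K+K^\dagger$ and $Y=i(K-K^\dagger)$ satisfy (3). Theorem 5 with trivial $S$, together with (F1), gives $Q(\mathcal N)>0$.

Conversely, the Kadison–Schwarz inequality shows that property (1) is preserved under composition with arbitrary encoding and decoding channels. It is also preserved under limits. If (1) held for all $n$ and $Q>0$, the identity qubit channel would satisfy (1). It does not: for $K=|1\rangle\langle0|$, inequality (1) reads $I\ge2|0\rangle\langle0|$. ∎

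In particular, $Q>0$ whenever some $K$ and some unit vectors $\varphi,\psi$ satisfy
$$\langle\varphi,\Lambda(K^\dagger K+KK^\dagger)\varphi\rangle<2|\langle\psi,\Lambda(K)\varphi\rangle|^2.\tag{11}$$

### (b) Private capacity

Suppose that (2) fails. Treat the $n$ uses as one channel with isometry $V$ into $BSE$, and call the two sides $\chi_B^2>\chi_E^2$.

Let $\varphi$ purify $\sigma$ on a reference system $A'$, and include $A'$ in $S$. Since $\sigma$ has full rank, there is a Hermitian $L$ on $A'$ with $\operatorname{Tr}_{A'}(L|\varphi\rangle\langle\varphi|)=\Delta$. Rescale $\Delta$ so that $\|L\varphi\|=1$. Then $\Omega=V\varphi$ and $w=L\Omega$ are orthonormal, because $\operatorname{Tr}\Delta=0$.

For Hermitian $X$ on $B$ we have $\langle w,X\Omega\rangle=\operatorname{Tr}X\mathcal B(\Delta)$. Hence some $X$ achieves
$$\|X\Omega-w\|^2=1-\chi_B^2.$$

We construct $Y$ by the infinitesimal form of Uhlmann's theorem. Take Schmidt bases for the cut $BS:E$, padding with zeros if necessary, and write
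$$\Omega=\sum_j\sqrt{p_j}\,|j\rangle|j\rangle,\qquad w=\sum_{j,k}c_{jk}|j\rangle|k\rangle.$$
Since $L$ acts on $BS$, we have $c_{jk}=0$ whenever $p_k=0$. Also,
$$2\,\mathcal E(\Delta)_{kj}=c_{jk}\sqrt{p_j}+\bar c_{kj}\sqrt{p_k}.$$
Define a Hermitian operator on $BS$ by
$$Y_{jk}=i\,\frac{c_{jk}\sqrt{p_k}-\bar c_{kj}\sqrt{p_j}}{p_j+p_k},$$
with value zero when $p_j+p_k=0$.

The $(j,k)$ coefficient of $iw-Y\Omega$ is $2i\sqrt{p_j}\,\mathcal E(\Delta)_{kj}/(p_j+p_k)$, and it is zero when $p_j+p_k=0$. Summing squared moduli and symmetrizing in $j,k$ gives $\|Y\Omega-iw\|^2=\chi_E^2$.

Thus (3) holds. Apply Theorem 5, discard the reference systems, and use (F1).

The other direction is due to Hirche [20]; we include the short argument. Positive capacity gives two block inputs $\rho_0,\rho_1$ whose outputs have trace distance above $0.9$ for Bob and below $0.1$ for Eve. We may take these inputs to have full rank. Set $\sigma=(\rho_0+\rho_1)/2$ and $\Delta=(\rho_0-\rho_1)/2$.

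If two outputs have trace distance $d$, their χ² lies in $[d^2,d]$. For the lower bound, take $K$ to be $d$ times the sign of their difference. For the upper bound, diagonalize the optimal $K$ and use $|\Delta_{jj}|\le\sigma_{jj}$ at the output. Since $0.9^2>0.1$, inequality (2) fails. ∎

## 4. Proof of Theorem 1

### (a) Gaussian channels

Put $\tau=\det M$ and $\nu=\sqrt{\det N}$. Complete positivity gives $\nu\ge|1-\tau|$. By [4], the channel is antidegradable (two-extendible) if and only if $\nu\ge\frac12+|\tau-\frac12|$. Given complete positivity, this is equivalent to $\nu\ge\tau$. So $Q=0$ in that case.

Now suppose $\nu<\tau$. Then $N'=M^{-1}NM^{-T}$ has determinant less than 1. Hence some $\Sigma\in SL_2(\mathbb R)$ satisfies $\operatorname{Tr}\Sigma N'\Sigma^T<2$.

Let $\mathbf r_{\rm in}$ and $\mathbf r_{\rm out}$ be the quadrature vectors, with any constant displacement removed. Define
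$$(X_0,Y_0)^T=\Sigma\,\mathbf r_{\rm in},\qquad(X,Y)^T=\Sigma M^{-1}\mathbf r_{\rm out}.$$
Then $[X_0,Y_0]=2i$. The pair $(X,Y)$ has the same means as $(X_0,Y_0)$, and its covariance is larger by $\Sigma N'\Sigma^T$.

Let $\varphi,\psi$ be the vacuum and one-photon states of the mode $(X_0,Y_0)$, so that $X_0\varphi=\psi$ and $Y_0\varphi=i\psi$. For $K=(X-iY)/2$ we obtain
$$\langle\psi,\Lambda(K)\varphi\rangle=1,\qquad\langle\varphi,\Lambda(K^\dagger K+KK^\dagger)\varphi\rangle=1+\tfrac12\operatorname{Tr}\Sigma N'\Sigma^T<2.$$
This is (11).

It remains to reduce to finite dimensions. Restrict the input to $\operatorname{span}(\varphi,\psi)$. Let Bob test the projector $\Pi_l$ onto at most $l$ photons, and output an erasure flag if the test fails. Replace $K$ by $\Pi_lK\Pi_l$, extended by zero on the flag.

The outputs have finite mean photon number, and $K$ is linear in the quadratures. Therefore both sides of (11) converge to the values above as $l\to\infty$. For large $l$, the finite-dimensional channel has $Q>0$, and hence so does the original channel.

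The restricted inputs have bounded energy per use. Time-sharing with the vacuum therefore meets any positive photon-number constraint. ∎

### (b) and (c): qubit channels

**Lemma 8.** Suppose a qubit channel acts on Bloch vectors by $\mathbf x\mapsto M\mathbf x+\mathbf b$. If the two largest singular values of $M$ satisfy $t_1^2+t_2^2>1$, then $Q>0$.

*Proof.* Use the singular value decomposition of $M$. In a suitable input basis, there are output observables $O_1,O_2$ with $O_j^2=I$ and
$$\Lambda(O_1)=t_1\sigma_x+b_1I,\qquad\Lambda(O_2)=t_2\sigma_y+b_2I.$$
Take $K=t_1O_1-it_2O_2$, $\varphi=|0\rangle$ and $\psi=|1\rangle$. The left side of (11) is $2(t_1^2+t_2^2)$, and the right side is $2(t_1^2+t_2^2)^2$. ∎

Generalized amplitude damping has $t_1=t_2=\sqrt{1-\gamma}$ at every temperature. It is antidegradable for $\gamma\ge1/2$ [7]. This proves (b).

For independent flips, the two largest singular values are $t_j=1-2\delta_j$, so Lemma 8 gives achievability.

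For the converse, a channel is antidegradable exactly when its Choi state $\rho$ has a symmetric extension on the output. For two qubits this is equivalent to $\operatorname{Tr}\rho_B^2\ge\operatorname{Tr}\rho^2-4\sqrt{\det\rho}$ [26]. Here $\operatorname{Tr}\rho_B^2=1/2$, while
$$\operatorname{Tr}\rho^2-4\sqrt{\det\rho}=\frac{(1+t_1^2)(1+t_2^2)-(1-t_1^2)(1-t_2^2)}4=\frac{t_1^2+t_2^2}2.$$
This proves (c). ∎

## 5. Proof of Theorem 2

### A quantum version of the extremality lemma

A classical binary-input channel is *symmetric* if an involution of its outputs exchanges its two conditional laws $P_0,P_1$. Its χ²-capacity is
$$\sum_z\frac{(P_0(z)-P_1(z))^2}{2(P_0(z)+P_1(z))}.$$
We use the following result.

> **Lemma ([1, Lemma 1(3)]).** A symmetric binary-input channel with χ²-capacity at least $(1-2\delta)^2$ is less noisy than the binary symmetric channel $\mathrm{BSC}(\delta)$.

Here "less noisy" means that the output carries at least as much mutual information about every variable correlated with the input. For classical channels, this order passes to tensor powers [27].

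**Proposition 9.** Alice sends a bit $x$. Bob receives it through $\mathrm{BSC}(\delta)$. Eve receives $\rho_x$, where $\rho_1=W\rho_0W$ for a Hermitian unitary $W$. Put
$$\chi_E^2=\chi^2\Big(\frac{\rho_0-\rho_1}2\,\Big|\,\frac{\rho_0+\rho_1}2\Big).$$
Then the private capacity is positive if and only if $(1-2\delta)^2>\chi_E^2$.

*Proof.* Regard the input as a qubit that is measured in the standard basis. For $\sigma=I/2$ and $\Delta=\sigma_z/2$, the two sides of (2) are $(1-2\delta)^2$ and $\chi_E^2$. Theorem 4(b) gives achievability.

Conversely, let $K$ attain the maximum defining $\chi_E^2$. The operator $-WKW$ also attains it, so by concavity we may assume $WKW=-K$. Measuring $K$ then gives Eve a symmetric classical channel. By the variational formula, its χ²-capacity is at least $\chi_E^2$.

If $\chi_E^2\ge(1-2\delta)^2$, the lemma of [1] and data processing give $I(U;E^n)\ge I(U;B^n)$ for every ensemble and every $n$. ∎

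### The key distribution model

We use the standard asymptotic model [12, 14]. A symmetrized collective attack is a distribution $p_{ef}$ of a bit error $e$ and a phase error $f$. Eve holds the purification of the resulting Bell-diagonal state.

Alice's sifted bit $x$ is uniform, and Bob's bit is $y=x\oplus e$. Eve's state $\rho_x$ is obtained from
$$|\phi_x\rangle=\sum_{e,f}\sqrt{p_{ef}}\,(-1)^{fx}|e,f\rangle\tag{12}$$
by dephasing the register $e$. The attacks compatible with error rate $\delta$ are as follows.

* For BB84, they are all $p_{ef}$ with $\Pr(e=1)=\Pr(f=1)=\delta$.
* For the six-state protocol, $p_{00}=1-3\delta/2$ and the other three entries equal $\delta/2$.

With arbitrary classical processing and one-way public communication, the key rate is [28]
$$\sup_n\frac1n\ \max\ \big[I(U;y^n|T)-I(U;E^n|T)\big].\tag{13}$$
The maximum is over classical variables $(U,T)$ that Alice generates from $x^n$. We require one preprocessing to work against all compatible attacks. The usual reduction from coherent to collective attacks is given in [12, 29].

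Proposition 9 applies to (12), with $W=(-1)^f$. Adding the contributions of the two blocks $e=0,1$ gives
$$\chi_E^2=\sum_e\frac{4p_{e0}p_{e1}}{p_{e0}+p_{e1}}.\tag{14}$$

If the wiretap capacity is zero, then (13) vanishes, as one sees by conditioning on each value of $T$.

If the wiretap capacity is positive, Alice samples a label and a word $(U,c^n)$ from an ensemble with positive advantage. She announces $T=x^n\oplus c^n$, which is independent of $(U,c^n)$. Given $T$, Bob and Eve hold the wiretap outputs for $c^n$, up to known unitaries. Hence (13) is positive.

**BB84.** Independent errors $e,f$ give $\chi_E^2=4\delta(1-\delta)=1-(1-2\delta)^2$. This attack leaves no key when $(1-2\delta)^2\le1/2$.

For every compatible attack, $\langle\phi_0,\phi_1\rangle=1-2\delta$. Eve's channel is therefore always a degraded version of the fixed channel
$$x\mapsto\sqrt{1-\delta}\,|0\rangle+(-1)^x\sqrt\delta\,|1\rangle,$$
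which also has $\chi_E^2=4\delta(1-\delta)$. If $(1-2\delta)^2>1/2$, Proposition 9 gives an ensemble with positive advantage against this channel. The same ensemble works uniformly against every compatible attack.

**Six-state protocol.** Here (14) equals $\delta(3-4\delta)/(1-\delta)$. The condition $(1-2\delta)^2>\chi_E^2$ rearranges to $4\delta(1-\delta)(2-\delta)<1$. ∎

The exact six-state value, $0.16243\ldots$, corrects the last digit of the numerical upper bound $0.1623$ reported in [12].

## 6. Proof of Theorem 3

The depolarizing channel is $\mathcal D(\rho)=\lambda\rho+(1-\lambda)\operatorname{Tr}(\rho)I/2$, with $\lambda=1-4p/3$.

**Private capacity.** On standard-basis inputs, $\mathcal D$ and its complement form the six-state wiretap channel above, with $\delta=2p/3$. The private capacity is therefore positive for $p<0.24365\ldots$.

**Quantum capacity.** Lemma 8 already gives $Q>0$ for $\lambda^2>1/2$, that is, for $p<0.2196\ldots$. Three qubits do better.

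Let $\varphi$ and $\psi$ be the uniform superpositions of the three-bit strings of weight 1 and weight 2, respectively. Put
$$\rho=\mathcal D^{\otimes3}(|\varphi\rangle\langle\varphi|),\qquad C=\mathcal D^{\otimes3}(|\psi\rangle\langle\varphi|).$$
In an eigenbasis of $\rho$, with eigenvalues $p_j$, take $K_{jk}=C_{jk}/(p_j+p_k)$. Then (11) reads $F<2F^2$, where
$$F=\sum_{j,k}\frac{|C_{jk}|^2}{p_j+p_k}.$$
It therefore suffices to show $F>1/2$.

Write $t=\lambda^2$, $a=(1+\lambda)/2$ and $b=(1-\lambda)/2$. Let $\tau_0=\operatorname{diag}(a,b)$, $\tau_1=\operatorname{diag}(b,a)$ and $\sigma_+=\sigma_-^\dagger=|1\rangle\langle0|$. With each sum running over the distinct orderings of its tensor factors,
$$3\rho=\sum\tau_1\otimes\tau_0\otimes\tau_0+t\sum\sigma_+\otimes\sigma_-\otimes\tau_0,$$
$$3C=\lambda\sum\sigma_+\otimes\tau_1\otimes\tau_0+\lambda t\sum\sigma_+\otimes\sigma_+\otimes\sigma_-.$$

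The operator $\rho$ preserves Hamming weight, and $C$ raises it by one. Index the strings of weight 1 and 2 by the position of their minority bit. The blocks of $3\rho$ are:

* weight 0: the entry $3a^2b$;
* weight 1: diagonal $a^3+2ab^2$, off-diagonal $ta$;
* weight 2: diagonal $2a^2b+b^3$, off-diagonal $tb$;
* weight 3: the entry $3ab^2$.

The $1\to2$ block of $3C$ has diagonal $\lambda t$ and off-diagonal $\lambda(1+t)/2$. Every entry of its $0\to1$ and $2\to3$ blocks equals $2\lambda ab$.

Split each three-dimensional weight space into its symmetric vector and the orthogonal complement. The nonzero terms of $F$ are then:

| Transition | Multiplicity | $\lvert C_{jk}\rvert^2$ | $p_j+p_k$ |
|---|---|---|---|
| $0\to1$ | 1 | $4ta^2b^2/3$ | $a(1+b+2t)/3$ |
| $1\to2$, symmetric | 1 | $t(1+2t)^2/9$ | $(1+3t)/4$ |
| $1\to2$, complement | 2 | $t(1-t)^2/36$ | $(1-t)/4$ |
| $2\to3$ | 1 | $4ta^2b^2/3$ | $b(1+a+2t)/3$ |

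Using $a+b=1$ and $4ab=1-t$, we obtain
$$F=t\left[\frac{4(1+2t)^2}{9(1+3t)}+\frac{2(1-t)}9+\frac{6(1-t^2)}{9+23t+16t^2}\right].$$
At $t=0.497$, the three bracketed terms exceed $0.7094$, $0.1117$ and $0.1852$. Hence $F>0.497\times1.0063>1/2$, and $Q>0$ at this noise level.

Every $p\le0.2212$ has $\lambda>\sqrt{0.497}$. Since Bob can add depolarizing noise himself, the theorem follows. ∎

## 7. What remains open

The proof of Theorem 5 establishes positivity but gives no explicit rate or blocklength. The rates near threshold may be extremely small. The criteria of Theorem 4 involve every blocklength, so they are not a decision procedure. The quantum threshold of the depolarizing channel remains undetermined within $[0.2212,\,0.25]$.
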